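\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vp}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\par\medskip}

\begin{document}

\title{Free continuum limits for arbitrary bare potentials\\
and the spin waves of $O(N)$ theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mean field flow equations have suggested that nonpolynomial bare actions
might lead to interacting scalar fields in four dimensions. We study such
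actions without the mean field approximation, for nearest neighbour lattice
fields in $d\ge3$ dimensions with any number of components and an arbitrary
local potential. Without wave function renormalisation, the continuum limit
of each fixed theory in a pure phase exists and is a {\it massless free
field} of covariance $Z/p^2$, with $0\le Z\le1$. If the potential depends on
the cutoff, the field is close to a free one on all but a bounded number of
dyadic scales. The bound does not depend on the potential.

For $O(N)$ theories $Z$ is strictly positive on the Goldstone modes. This
proves the {\it spin wave picture for every $N\ge2$ in the whole ordered
phase}. The proofs use neither expansions nor Griffiths type inequalities.
They rest on the fact that the states are reflection positive with respect
to diagonal planes, which we prove without knowing that they are unique. We
do not exclude interacting limits with infinite wave function
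renormalisation, or with a coupling that vanishes in the ultraviolet.
\end{abstract}

\section{Introduction}

The renormalisation group predicts that the long distance behaviour of a
scalar field is often that of a free field, whatever its interaction at the
scale of the cutoff. In four dimensions this prediction is called
triviality. Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} proved it for
$\vp^4$ theory above four dimensions, and Aizenman and Duminil-Copin
\cite{ADC} proved it for one component in four dimensions. These proofs hold
at any coupling, but they use correlation inequalities which tie them to
special potentials and to one or two components. Renormalisation group
methods reach $N$ components, at weak coupling \cite{GK,BBS}.

Kopper \cite{Kop} asked what happens if the bare action contains infinitely
many irrelevant terms. In the mean field limit of the flow equations he
found scale invariant non-Gaussian solutions, and asymptotically free ones;
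see \cite{KW,Kop2} for later developments. To examine the question for the
functional integral itself, one needs arguments which are insensitive to the
shape and the size of the potential.

The same need arises in an older problem. In the ordered phase of an $O(N)$
theory in $d\ge3$ dimensions, the transverse components of the field should
become free massless fields at large distances. These are the spin waves of
the Heisenberg model, and the Goldstone bosons of the $O(4)$ Higgs sector.
The bounds of Fr\"ohlich, Simon and Spencer \cite{FSS} and of Mermin
\cite{Mer} determine the order of magnitude of their propagator in momentum
space. Finer results have required low temperatures. Among them are the
asymptotic expansions of \cite{BFLLS,GO}, the multiscale expansion of
Balaban and O'Carroll \cite{BO}, and the analysis of the Villain model by
Dario and Wu \cite{DW}. For general $N$ even the uniqueness of the Gibbs
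states is out of reach, as noted in \cite{GM}.

In this paper we treat both problems for nearest neighbour lattice fields.
We normalise the field canonically, so that the bare interaction has no wave
function counter term, as in \cite{Kop}. For a fixed but arbitrary bare
potential we prove that the continuum limit exists and is a massless free
field (Theorem \ref{fixed}). For potentials depending on the cutoff, the
field can stay away from the free ones only on a number of dyadic scales
which is bounded uniformly in the potential (Theorem \ref{uniform}). In
particular, no choice of irrelevant terms gives a scale invariant
interacting limit in this normalisation. For $O(N)$ theories we obtain free,
nondegenerate spin waves whenever the magnetisation does not vanish (Theorem
\ref{goldstone}). To our knowledge this was not previously known in the
whole ordered phase for any $N\ge3$.

The guiding idea is the theorem of Jost, Schroer and Pohlmeyer
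\cite{SW,Poh}: a Wightman field with a free two-point function is free.
Baumann \cite{Bau} drew related conclusions from canonical commutation
relations. These theorems presuppose Lorentz invariance, which is not
available for a limit of lattice fields. We use reflection positivity with
respect to diagonal planes instead. Periodic boundary conditions do not
provide this property, and it is usually obtained from uniqueness of the
state. We derive it from the Gibbs equations (Theorem \ref{rp}). The reason
is that a Gibbs measure is determined by its restriction to two adjacent
layers, just as a solution of a second order equation is determined by its
Cauchy data.

Several other steps adapt known ideas. The entropy argument in section
\ref{sec:rp} is modelled on the proof of the variational principle
\cite{Geo}. The comparison of axes and diagonals goes back to Messager and
Miracle-Sol\'e \cite{MMS}; in momentum space it appears in \cite{ADC},
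together with the monotone quantity (\ref{z}). Our continuation argument is
a euclidean form of the Reeh--Schlieder theorem \cite{SW}. Martingale
characterisations of the free field can be found in \cite{AP}.

We do not settle the triviality problem for arbitrary potentials. If the
wave function renormalisation is infinite, our limit is the zero field, and
we say nothing about other normalisations. Nor do we exclude a cutoff
dependent interaction which fades logarithmically in the ultraviolet, as it
does for the asymptotically free solutions of \cite{Kop}.

In section \ref{sec:theory} we define the theories and their states. Section
\ref{sec:rp} establishes reflection positivity. The continuum limit is
studied in section \ref{sec:limit}: the two-point function in
\ref{ssec:two}, composite fields in \ref{ssec:comp}, and the higher
$n$-point functions in \ref{ssec:higher}. The results are collected in
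\ref{ssec:results} and applied to $O(N)$ theories in section \ref{sec:on}.

\section{The regularised theory}
\label{sec:theory}

\subsection{Bare actions and their states}

We fix $d\ge3$ and $N\ge1$. Constants $C$ depend only on $d$ and $N$ unless
stated otherwise. The ultraviolet cutoff is the lattice $\Z^d$, and the
field takes values $\vp_x\in\R^N$. The bare action is
\begin{equation}
\frac12\sum_{x\sim y}|\vp_x-\vp_y|^2+\sum_xV(\vp_x)\ ,
\end{equation}
where the first sum runs over nearest neighbour bonds. We encode the
potential in a probability measure $\nu(d\vp)\propto e^{-V(\vp)}d\vp$ on
$\R^N$, and assume nothing else about $V$. We also admit measures $\nu$
without a density. For example, the uniform measure on the sphere of radius
$\sqrt\beta$ gives the $O(N)$ spin model at inverse temperature $\beta$.

For a finite set $\La$ and a configuration $\eta$ outside $\La$ let
\begin{equation}
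\gamma_\La^\eta(d\vp)\ \propto\ e^{-S_\La(\vp,\eta)}\prod_{x\in\La}\nu(d\vp_x)\ ,
\qquad
S_\La=\frac12\sum_{x\sim y,\ \{x,y\}\cap\La\neq\emptyset}|\vp_x-\vp_y|^2\ .
\end{equation}
A Gibbs measure is a probability measure with these conditional laws. By a
{\it state} we mean a translation invariant Gibbs measure
$\mu=\langle\,\cdot\,\rangle$ with $\langle|\vp_0|^2\rangle<\infty$ which
obeys Gaussian domination:
\begin{equation}
\Big\langle\exp\sum_{x,j}g_{x,j}\cdot(\vp_{x+e_j}-\vp_x)\Big\rangle
\le\exp\frac12\sum_{x,j}|g_{x,j}|^2
\label{gd}
\end{equation}
for all finitely supported $g$. A pure phase is a state which is ergodic
under translations.

The usual infinite volume limits are states. Indeed (\ref{gd}) holds on tori
of even side for every $\nu$ \cite{FSS}. If
$\int e^{a|\vp|^2}d\nu<\infty$ for some $a>0$, Jensen's inequality gives on
the torus
\[
a\,\langle|\vp_0|^2\rangle\le\log\int e^{a|\vp|^2}d\nu+d\int|\vp|^2d\nu\ .
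\]
So the periodic measures are tight, and all their limit points are states.

We write $\epsilon(p)=\sum_j(2-2\cos p_j)$, and $\epsilon(k)=2-2\cos k$ for
real $k$. By the second order term of (\ref{gd}), the spectral measure of
$\vp$ has, away from $p=0$, a matrix valued density $\hat G$ with respect to
$dp/(2\pi)^d$, and
\begin{equation}
0\le\hat G(p)\le1/\epsilon(p)\ .
\label{ir}
\end{equation}
In particular the sets $\{p_i\pm p_j=\pi\}$ carry no spectral weight, so
that
\begin{equation}
\frac1m\sum_{k=0}^{m-1}(-1)^k\vp_{y+kw}\ \to\ 0\quad\mbox{in }L^2\ ,
\qquad w=e_i\pm e_j\ ,\ \ i\neq j\ .
\label{stag}
\end{equation}

In an ergodic state set $M=\langle\vp_0\rangle$. The spectral measure of
$\vp-M$ has no atom at $0$, so $\hat G$ is the Fourier transform of
$G^{ab}(x)=\langle\vp^a_0;\vp^b_x\rangle$. The canonically normalised field
at lattice spacing $1/L$ is
\begin{equation}
\Phi_L(f)=L^{-\frac{d+2}2}\sum_xf(x/L)\cdot(\vp_x-M)\ ,\qquad
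f\in C_c^\infty(\R^d,\R^N)\ .
\end{equation}
Apply (\ref{gd}) to the gradients of finitely supported approximations of
the lattice Green potential of $f(\cdot/L)$. Using (\ref{ir}) and Fatou's
lemma we get, uniformly in $\nu$ and in the ergodic state,
\begin{equation}
\langle e^{\Phi_L(f)}\rangle\le e^{\frac12\|f\|_{-1}^2+o(1)}
\quad(L\to\infty)\ ,\qquad\|f\|_{-1}^2=(f,(-\Delta)^{-1}f)\ .
\label{subg}
\end{equation}
For a matrix $Z\ge0$, the {\it free field of covariance $Z/p^2$} is the
centred Gaussian field with $\E\,\Phi(f)^2=(f,Z(-\Delta)^{-1}f)$.

\subsection{Mirrors}

A {\it normal} is one of the vectors $n=\pm e_i$ or $n=\pm e_i\pm e_j$,
$i\ne j$. It divides the lattice into layers $\Ga_t=\{n\cdot x=t\}$,
$t\in\Z$. Each bond lies in one layer or joins two adjacent ones. The
reflection $\theta$ in a layer preserves $\Z^d$, and we call the layer a
{\it mirror}.

A measure is {\it reflection positive} for $\Ga_t$ if it is invariant under
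$\theta$ and $\langle F\,\theta F\rangle\ge0$ for all real $F\in L^2$
depending on $\{n\cdot x\ge t\}$. It suffices to check this for bounded
continuous local $F$. A state is {\it regular} if it is reflection positive
for all mirrors. A regular state is invariant under all symmetries of the
lattice, and its matrices $\hat G(p)$ are real and symmetric.

\section{Reflection positivity of the states}
\label{sec:rp}

We fix a normal $n$. The plan is to show that two layers determine a Gibbs
measure, and then to build a reflection positive Gibbs measure from two
layers of a given state.

\begin{lemma}
\label{cauchy}
Assume that $\nu$ has a density. Let $\mu,\mu'$ be Gibbs measures with
finite second moments which satisfy (\ref{stag}) for $w\perp n$. If they
agree on $\Ga_0\cup\Ga_1$, they are equal.
\end{lemma}

\pf Suppose that they agree on $U=\Ga_a\cup\dots\cup\Ga_b$ with $a<b$. By
symmetry and induction it suffices to add the layer $\Ga_{b+1}$. For
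$x\in\Ga_b$ let $\psi_x$ be the sum of the $\vp_y$ over the neighbours
$y\in\Ga_{b+1}$ of $x$. All other neighbours of $x$ lie in $U$.

Take a finite set $B\subset\Ga_b$ and write $\omega=\vp_{U\setminus B}$ and
$\psi=(\psi_x)_{x\in B}$. The conditional law of $\vp_B$, given all other
variables, has the form
\[
\mathcal N(\omega,\psi)^{-1}\,e^{\psi\cdot\vp_B}\,h(\omega,\vp_B)\,\nu^B(d\vp_B)\ ,
\]
where $h$ and $\mathcal N$ are positive and the same for $\mu$ and $\mu'$.
Given $\omega$ alone, the density of $\vp_B$ with respect to $h\,\nu^B$ is
therefore the Laplace transform of
\begin{equation}
\mathcal N(\omega,\psi)^{-1}\mu(d\psi\,|\,\omega)\ .
\label{lapl}
\end{equation}
For almost every $\omega$, the Laplace transforms belonging to $\mu$ and
$\mu'$ are finite and equal $\nu^B$-almost everywhere, hence on a set of
positive Lebesgue measure. They are analytic in the interior of the convex
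set on which both are finite. So they agree on an open set, and the two
measures (\ref{lapl}) coincide. As $B$ is arbitrary, the joint law of
$\vp_U$ and $(\psi_x)_{x\in\Ga_b}$ is the same under $\mu$ and $\mu'$.

If $n$ points along an axis, then $\psi_x=\vp_{x+n}$ and we are done. If,
say, $n=e_1-e_2$, the $\psi_x$ are the sums $\vp_y+\vp_{y+w}$ with
$y\in\Ga_{b+1}$ and $w=e_1+e_2$. Thus $\vp_y-(-1)^k\vp_{y+kw}$ is a finite
linear combination of them. By (\ref{stag}), its average over $k<m$
converges to $\vp_y$ under both measures.
\qed

\begin{lemma}
\label{glue}
Let $\mu$ be a state. There is a Gibbs measure $\tilde\mu$ which is
reflection positive for $\Ga_0$, and which agrees with $\mu$ on
$\Ga_0\cup\Ga_1$ and on each single layer.
\end{lemma}

\pf Let $x_\perp$ be the component of $x$ orthogonal to $n$. For an integer
$r\ge1$ set
\[
\La=\{x\in\Z^d:\ 0\le n\cdot x\le2r,\ |x_\perp|\le r\}\ ,\qquad
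\La_t=\La\cap\Ga_t\ .
\]
We denote relative entropy by $D$. In this proof constants may depend on
$\mu$.

{\it A reference measure.} For two boundary conditions $\eta,\eta'$ we have
\[
D(\gamma^\eta_\La\|\gamma^{\eta'}_\La)+D(\gamma^{\eta'}_\La\|\gamma^\eta_\La)
=\sum_{x\in\La,\ y\notin\La,\ x\sim y}
\big(\gamma^\eta_\La(\vp_x)-\gamma^{\eta'}_\La(\vp_x)\big)\cdot(\eta_y-\eta'_y)\ .
\]
If $\eta,\eta'$ are independent samples of $\mu$, the mean of this sum is at
most $Cr^{d-1}$. Since $\mu_\La=\int\gamma^\eta_\La\,\mu(d\eta)$ and $D$ is
convex, there is an $\eta'$ such that $\gamma=\gamma_\La^{\eta'}$ satisfies
$D(\mu_\La\|\gamma)\le Cr^{d-1}$.

{\it Two trial measures.} The reflection in $\Ga_t$ maps $\La_{t-1}$ onto
$\La_{t+1}$, and on this layer it acts as a lattice translation. We can
therefore define a Markov chain $\pi$ on the layers $\La_0,\dots,\La_{2r}$
as follows. For even $t$, its law on the block $\La_t\cup\La_{t+1}$ is that
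of $\mu$. For odd $t$, it is the mirror image of the law on an adjacent
block. Define $\pi'$ in the same way with the parities exchanged. Both
chains agree with $\mu$ on each $\La_t$.

For a measure $\rho$ on configurations in $\La$, let $D_{t,t+1}$ and $D_t$
be the entropies of its marginals on blocks and layers, relative to products
of $\nu$. The chain rule gives
\[
D(\rho\|\nu^\La)\ge\sum_{t=0}^{2r-1}D_{t,t+1}-\sum_{t=1}^{2r-1}D_t\ ,
\]
with equality for Markov chains. Block entropies are invariant under
reflections. Hence
$D(\pi\|\nu^\La)+D(\pi'\|\nu^\La)\le2D(\mu_\La\|\nu^\La)$. In the same way
$\pi(S_\La)+\pi'(S_\La)=2\mu_\La(S_\La)$ for the boundary condition $\eta'$.
Since $D(\rho\|\gamma)=D(\rho\|\nu^\La)+\rho(S_\La)+{\rm const}$, we obtain
\begin{equation}
D(\pi\|\gamma)\le D(\pi\|\gamma)+D(\pi'\|\gamma)\le2D(\mu_\La\|\gamma)\le Cr^{d-1}\ .
\label{surface}
\end{equation}

{\it The limit.} Average the translates of $\pi$ by $-a$, over all
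$a\in\La$ with $n\cdot a$ even. Let $\tilde\mu$ be a weak limit point as
$r\to\infty$. One exists because all one-site marginals are the same. By
construction $\tilde\mu$ has the marginals stated in the lemma. Given a
layer of $\pi$, the two sides are independent, and their laws are mirror
images as far as both are defined. So $\tilde\mu$ is reflection positive for
$\Ga_0$.

It remains to check the Gibbs property. Take a finite set $B$, and a finite
set $B'$ containing $B$ and its neighbours. For disjoint translates
$B_i'\subset\La$ of $B'$ we have
\[
\sum_iD\big(\pi_{B'_i}\,\big\|\,\pi_{B'_i\setminus B_i}\otimes\gamma_{B_i}\big)
\le D(\pi\|\gamma)\ .
\]
To see this, condition on the complement of the $B_i$ and reveal the $B_i$
one by one. Under $\gamma$ the conditional laws are the kernels
$\gamma_{B_i}$. Apply the chain rule, and use convexity to drop the
conditioning outside $B_i'$.

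The translates of $B'$ in $\La$ split into a bounded number of disjoint
families, and there are of order $r^d$ of them. By (\ref{surface}) the
average term is thus $O(1/r)$, with a constant depending on $B'$. Pinsker's
inequality now gives $\tilde\mu(F)=\tilde\mu(\gamma_BF)$ for bounded
continuous $F$ depending on $B'$, because $\gamma_BF$ is again continuous.
\qed

Condition (\ref{stag}) for $w\perp n$ involves one layer at a time, so it
holds for $\tilde\mu$. By Lemma \ref{cauchy}, $\tilde\mu=\mu$. This proves

\begin{thm}
\label{rp}
If $\nu$ has a density, every state is reflection positive for all mirrors,
including the diagonal ones.
\end{thm}

The next lemma lets us reach singular measures $\nu$ and pure phases.

\begin{lemma}
\label{closed}
i) Let $\nu_i\to\nu$ weakly, and let $\mu_i$ be regular states for $\nu_i$
with bounded second moments. Then every weak limit point of the $\mu_i$ is a
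regular state for $\nu$.\\
ii) Almost every ergodic component of a regular state is a regular state.
\end{lemma}

\pf i) The kernels $\gamma^\eta_\La$ are weakly continuous in $(\nu,\eta)$.
Reflection positivity passes to weak limits, and so does (\ref{gd}).

ii) The components $\langle\,\cdot\,\rangle_\omega$ are translation
invariant Gibbs measures \cite[Ch.~14]{Geo} with finite second moments. By
the ergodic theorem, a translation invariant function is almost surely
measurable with respect to any half space. If $A$ is such a function and is
bounded, reflection positivity applied to $A-\theta A$ gives $\theta A=A$.
For invariant events $E$ it follows that
\[
\langle1_E\,\theta F\rangle=\langle1_EF\rangle\ ,\qquad
\langle1_E\,F\,\theta F\rangle=\langle1_EF\ \theta(1_EF)\rangle\ge0\ ,
\]
the second relation for $F$ depending on one half space. Using a countable
dense family of $F$, we see that almost every component is reflection
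positive for all mirrors.

Now let $F$ be the exponential in (\ref{gd}). We have
$\langle F\rangle_\omega^2\le\langle F\,\theta F\rangle_\omega$ for a
distant mirror, and $F\,\theta F$ is an exponential of the same kind with
$\sum|g|^2$ doubled. Iterating, and integrating over $\omega$, we find that
the $L^{2^k}$ norm of $\langle F\rangle_\omega$ is at most
$\exp\frac12\sum|g|^2$ for every $k$. So (\ref{gd}) holds almost surely for
a countable dense set of $g$, and then for all $g$.
\qed

\section{The continuum limit}
\label{sec:limit}

All states in this section are ergodic and regular. Given a normal $n$, we
write momenta as $p=q+kn$. Here $k\in(-\pi,\pi]$, and $q\perp n$ ranges over
the Brillouin zone of the lattice $\Ga_0$. Translations are denoted by
$\tau_x$, and
\[
P_\la(k)=\frac{1-\la^2}{1-2\la\cos k+\la^2}=\sum_{t\in\Z}\la^{|t|}e^{ikt}\ ,
\qquad|\la|<1\ .
\]
We first record the spectral representation in the form we need.

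\begin{lemma}
\label{spec}
Let $\ell\ge0$ be even. Let $X\in L^2$ be real, depend on the sites with
$\|x\|_1\le\ell/2$, and be invariant under all reflections in mirrors
through $0$. Write
\[
\langle X;\tau_xX\rangle=\int e^{ip\cdot x}\sigma(dp)\ ,\qquad
\sigma=\sigma_q(dk)\,\bar\sigma(dq)\ ,
\]
with probability measures $\sigma_q$. For almost every $q$ there is a
positive measure $\rho_q$ on $[-1,1]$ of mass at most $1$ such that
\[
\int e^{ikt}\sigma_q(dk)=\int\la^{|t|-\ell}\rho_q(d\la)\ ,\qquad|t|\ge\ell\ .
\]
\end{lemma}

\pf By reflection invariance $\sigma_q$ is even. Apply reflection positivity
for $\Ga_0$ to the real and imaginary parts of
$\sum_xa_x\tau_x(X-\langle X\rangle)$, summed over $n\cdot x\ge\ell/2$. With
$\alpha_t(q)=\sum_{x\in\Ga_t}a_xe^{iq\cdot x}$ this gives
\[
\int\sum_{s,t\ge\ell/2}\overline{\alpha_s(q)}\,\alpha_t(q)\,e^{ik(s+t)}\,d\sigma\ge0\ .
\]
Each $\alpha_t$ ranges over a dense subset of $L^2(\bar\sigma)$. So for
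almost every $q$, the Fourier coefficients of $\sigma_q$ with $t\ge\ell$
form a positive semidefinite Hankel matrix. They are bounded by $1$, and
hence are the moments of a measure on $[-1,1]$.
\qed

\subsection{The two-point function}
\label{ssec:two}

For $v\in\R^N$ take $X=v\cdot\vp_0$ and $\ell=0$. The spectral measure has a
density, so there are no atoms at $\la=\pm1$. After a change in the
normalisation of $\rho_q$ we get, for almost every $q$,
\begin{equation}
v\cdot\hat G(q+kn)\,v=\int_{(-1,1)}P_\la(k)\,\rho_q(d\la)\ .
\label{kl}
\end{equation}

\begin{lemma}
\label{smooth}
Let $r(p)={\rm dist}(p,\pi\Z^d)$. The function $\hat G$ is smooth where
$r(p)>0$, and
\begin{equation}
|\partial^\alpha\hat G(p)|\le C_\alpha\,r(p)^{-|\alpha|}\,\epsilon(p)^{-1}\ ,
\label{der}
\end{equation}
with constants independent of $\nu$ and of the state. The matrices
\begin{equation}
z_n(k)=\epsilon(kn)\,\hat G(kn)\ ,\qquad0<k\le1\ ,
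\label{z}
\end{equation}
lie between $0$ and $1$, and are nondecreasing in $k$.
\end{lemma}

\pf Since $|1-\la e^{ik}|\ge|\sin k|$, Cauchy's estimate gives
$|\partial_k^mP_\la|\le C_m|\sin k|^{-m}P_\la$. By (\ref{kl}) and
(\ref{ir}), the $m$-th derivative of $\hat G$ along $n$ is bounded by
$C_m|\sin k|^{-m}/\epsilon(p)$.

Given $p$, suppose that its coordinate farthest from $\pi\Z$ is $p_1$. For
$n=e_1$ we have $k=p_1$. For $n=e_1\pm e_j$ we have $k=(p_1\pm p_j)/2$
modulo $\pi$. These two values add up to $p_1$, so one of them is at
distance at least $r(p)/C$ from $\pi\Z$. We thus find a basis of normals
along which all pure derivatives obey (\ref{der}), in a ball of radius
$r(p)/C$ around $p$. Rescale this ball to unit size and multiply by a smooth
cutoff. Plancherel's theorem and Sobolev's inequality then bound the mixed
derivatives.

Finally $\epsilon(kn)=|n|^2\epsilon(k)$, and $\epsilon(k)P_\la(k)$ is
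nondecreasing on $[0,\pi]$ for every $\la\in(-1,1)$. The monotonicity
extends by continuity from almost every $q$ to $q=0$.
\qed

Consider a sequence of states $\mu_i$, possibly for different measures
$\nu_i$, and scales $L_i\to\infty$. We call the sequence {\it stable} if,
for $n=e_1$ and $n=e_1+e_2$ and for every $k>0$, the matrices $z_n(k/L_i)$
converge to a limit $Z_n$ which does not depend on $k$.

\begin{prop}
\label{two}
For a stable sequence the two limits $Z_n$ are equal to the same matrix $Z$,
and $L_i^{-2}\hat G_i(p/L_i)\to Z/|p|^2$ locally uniformly in $p\neq0$.
\end{prop}

\pf By polarisation we may consider one component $v\cdot\vp$, so that all
quantities are scalars. By (\ref{der}) the rescaled functions have locally
uniform limit points $g$. These have the symmetries of the lattice and
satisfy
\[
|\nabla g(p)|\le C|p|^{-3}\ ,\qquad g(kn)=Z_n/|kn|^2\ .
\]
Consequently $|p|^2g(p)\to Z_n$ along every line $p=q+kn$ as $k\to\infty$.

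Let $q$ be small and $|k|\le\pi/2$. For $\la\le0$ we have
$P_\la(k)\le P_\la(\pi/2)$. By (\ref{ir}) the contribution of these $\la$ to
(\ref{kl}) is bounded by $C$, and it disappears upon rescaling. The
contribution of $\la>0$ has the form
\[
F(s)=\int\frac{m(da)}{s+a}\ ,\qquad s=\epsilon(k)\ ,
\]
with a positive measure $m$ on $(0,\infty)$. The function $F$ decreases and
$sF$ increases. Unless $F=0$, the function $1/F$ is concave, since
$2F'^2\le FF''$ by the Schwarz inequality. These properties pass to
$g(q+kn)$ as a function of $s=k^2$.

If one of the $Z_n$ vanishes, then $g=0$ because $sg$ increases, and we are
done. Otherwise $g>0$, and $1/g(q+kn)$ is concave in $k^2$ with asymptotic
slope $|n|^2/Z_n$. Let $Z$ be the larger of the two $Z_n$. Then
\[
u(p)=1/g(p)-|p|^2/Z
\]
is nondecreasing in $|k|$ on every line $q+kn$, for every normal $n$.

Let $p$ have nonnegative coordinates and $p_1>0$. Moving along the axes, we
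can lower $p_2,\dots,p_d$ to $0$, and $u$ does not increase. Moving along
diagonals, we can replace $(p_1,p_j)$ by $(p_1+p_j,0)$, and $u$ does not
decrease. Hence
\begin{equation}
u(p_1e_1)\le u(p)\le u(\|p\|_1e_1)\ .
\label{chain}
\end{equation}
Now $u(te_1)=at^2$ and $u(te_1+te_2)=bt^2$, where $a,b\ge0$ and one of them
is zero. By (\ref{chain}) we have $a\le b\le4a$. So both vanish, and $u=0$
by (\ref{chain}) again.
\qed

\subsection{Clustering of composite fields}
\label{ssec:comp}

A limit of ergodic measures need not be ergodic. To exclude mixtures of free
fields we need a uniform rate of clustering. This is a lattice substitute
for the unitarity bound on scaling dimensions.

\begin{lemma}
\label{cluster}
Let $X$ be as in Lemma \ref{spec}, with $\ell\ge2$ and variance at most $1$.
If $Q$ is a cube of side $R\ge\ell$, then
\[
{\rm Var}\Big(R^{-d}\sum_{x\in Q}\tau_xX\Big)\le C\,(\ell/R)^{1/6}\ .
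\]
\end{lemma}

\pf We first claim that, on $0<|k|\le1$, the measure $\sigma_q$ has a
density $f_q$ which differs by at most $C\ell$ from
\[
\frac1{2\pi}\int_{[1-\frac1{2\ell},\,1)}\la^{-\ell}P_\la(k)\,\rho_q(d\la)\ .
\]
To check this, compare Fourier coefficients using Lemma \ref{spec}. The
terms with $|t|<\ell$ contribute $O(\ell)$, because $\la^{-\ell}\le2$ on the
range of integration. For $|t|\ge\ell$ and $\la<1-1/2\ell$, the geometric
series is bounded by $2/|1-\la e^{ik}|\le4\ell$. The points $\la=\pm1$
produce singularities only at $k=0$ and $k=\pi$. This proves the claim. For
$0<k\le k'\le1$ it follows that
\begin{equation}
f_q(k')\le f_q(k)+C\ell\ ,\qquad
f_q(k)\le C\,(k'/k)^2\,\big(f_q(k')+\ell\big)\ .
\label{harnack}
\end{equation}

Let $\ell\de\le10^{-3}$ and $K=(\ell\de)^{-1/3}$. Consider the sets
\begin{align*}
A&=\{\de/2\le p_1\le\de,\ \ |p_2|,|p_3|\le\de\}\ ,\\
A'&=\{K\de\le p_1\le K\de+\de,\ \ |p_2|,|p_3|\le\de\}\ .
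\end{align*}
The second inequality in (\ref{harnack}), for $n=e_1$, gives
$\sigma(A)\le CK^2(\sigma(A')+\ell\de)$. Next, the sets
\[
A'-s_1e_1-s_2(e_1-e_2)-s_3(e_1-e_3)\ ,\qquad s_j\in5\de\Z\cap[0,K\de/10]\ ,
\]
are disjoint, and there are at least $K^3/C$ of them. Each is reached from
$A'$ by three moves along normals, during which $k$ decreases and stays
positive. By the first inequality in (\ref{harnack}), each has measure at
least $\sigma(A')-C\ell\de$. The total mass of $\sigma$ is at most $1$, so
$\sigma(A')\le C(K^{-3}+\ell\de)$. We conclude that
$\sigma(A)\le C(\ell\de)^{1/3}$.

The punctured cube $\{0<\|p\|_\infty\le\de\}$ is covered by the images under
lattice symmetries of the sets $A$ at the scales $2^{-j}\de$, $j\ge0$. By
ergodicity $\sigma(\{0\})=0$. Hence
$\sigma(\|p\|_\infty\le\de)\le C(\ell\de)^{1/3}$, and this is trivially true
also for $\ell\de>10^{-3}$. The variance in the lemma is at most
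$\sigma(\|p\|_\infty\le\de)+C(R\de)^{-2}$. Take $\de=(\ell R)^{-1/2}$.
\qed

\subsection{The higher $n$-point functions}
\label{ssec:higher}

\begin{prop}
\label{gauss}
Along a stable sequence, $\Phi_{L_i}$ converges in law and with all moments
to the free field of covariance $Z/p^2$.
\end{prop}

\pf By (\ref{subg}) there are subsequential limits $\Phi$, to which all
moments converge, and
\begin{equation}
\E\,e^{\Phi(f)}\le e^{\frac12\|f\|_{-1}^2}\ .
\label{subg2}
\end{equation}
By Proposition \ref{two} and (\ref{ir}), the covariance of $\Phi$ is
$Z/p^2$. We have to show that $\Phi$ is Gaussian.

The field $\Phi$ is translation invariant, and it is reflection positive for
every hyperplane orthogonal to a normal $n$. Call a polynomial in finitely
many $\Phi(f)$ an {\it observable}. Suppose that observables $A$ and $B$ are
supported on opposite sides of such a hyperplane, with $n$ pointing towards
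$B$. Translations along $n$ act as a self-adjoint contraction semigroup on
the Osterwalder--Schrader space \cite{GJ}. Therefore
\begin{equation}
s\mapsto\E[A\ \tau_{sn}B]\quad\mbox{is continuous for $s\ge0$ and analytic for $s>0$.}
\label{ana}
\end{equation}

Set $\xi(f)=\Phi(-\Delta f)$, so that
$\E\,\xi(f)\xi(g)=\int\nabla f\cdot Z\nabla g$. If $f$ is supported strictly
on one side of the hyperplane, then $\E[\xi(f)\,\theta\xi(f)]=0$. The
Schwarz inequality for the reflection positive form gives
\begin{equation}
\E[\xi(f)\,A]=0\quad\mbox{for every observable $A$ on the other side.}
\label{null}
\end{equation}

{\it Step 1: the field equation in the presence of a second field.} Fix an
observable $F$ supported in $\{x_1<0\}$. Let $x\neq y$ be points of
$\{x_1>0\}$. We claim that
\begin{equation}
\E[\xi(f)\,\Phi(g)\,F]=0
\label{sep}
\end{equation}
whenever $f$ and $g$ are supported close enough to $x$ and to $y$.

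There is a normal $n$ with $n\cdot x>n\cdot y$ and $n_j\ne0$ for some
$j\ge2$. Indeed, take $n=\pm e_j$ if $x_j\ne y_j$ for some $j\ge2$, and
$n=\pm e_1+e_2$ otherwise. After relabelling and reflecting coordinates we
may assume $n_2>0$. Consider
\[
W(s_1,s_2,s_3)=\E[\xi(f)\,\Phi(g)\,\tau_aF]\ ,\qquad
a=-s_1e_1-s_2(e_1+e_2)-s_3e_2\ .
\]
Fix $s_1,s_2\ge0$. For large $s_3$, a hyperplane orthogonal to $n$ separates
$f$ from both $g$ and $\tau_aF$. Then $W=0$ by (\ref{null}).

If $s_2$ is large, then (\ref{ana}) applies to the variable $s_3\ge0$, with
the normal $e_2$. Hence $W(s_1,s_2,0)=0$ for large $s_2$. If $s_1$ is large,
then (\ref{ana}) applies to $s_2\ge0$, with the normal $e_1+e_2$. Hence
$W(s_1,0,0)=0$ for large $s_1$. Finally (\ref{ana}) applies to $s_1\ge0$,
with the normal $e_1$. So $W(0,0,0)=0$, which is (\ref{sep}).

{\it Step 2: the contact term.} For scalar test functions supported in
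$\{x_1>0\}$ let
\[
B^{ab}(f,g)={\rm Cov}\big(\xi^a(f)\,\Phi^b(g),\ F\big)\ .
\]
By (\ref{sep}), used for $F$ and for the constant $1$, the kernel of
$B^{ab}$ is supported on the diagonal. Locally we thus have
$B^{ab}(f,g)=\sum_{|\alpha|\le m}(c_\alpha,\,g\,\partial^\alpha f)$ with
distributions $c_\alpha$. By (\ref{subg2}),
\[
|B^{ab}(f,g)|\le C_F\,\|\nabla f\|_2\,\|g\|_{-1}\ .
\]
It follows that $B^{ab}(e^{ip\cdot x}f,e^{-ip\cdot x}g)$ is bounded in $p$.
It is also a polynomial in $p$, whose terms of degree $m$ are
$\sum_{|\alpha|=m}(ip)^\alpha(c_\alpha,fg)$. So only $c_0$ survives:
$B^{ab}(f,g)=(c^{ab},fg)$.

The symmetry $B^{ab}(f,\Delta g)=B^{ba}(g,\Delta f)$ now says that
$c^{ab}\Delta g=\Delta(c^{ba}g)$ for all $g$. Comparing coefficients, we
find $c^{ab}=c^{ba}$ and $\nabla c^{ab}=0$. With this constant matrix $c$,
for vector valued $f$ supported in $\{x_1>0\}$,
\begin{equation}
{\rm Cov}\big(\xi(f)^2,F\big)=\int\nabla f\cdot c\,\nabla f\ .
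\label{contact}
\end{equation}

Take $f=v\,\psi(\cdot-a)$ with a radial test function $\psi\neq0$. Average
(\ref{contact}) over $a$ in a cube of side $R$ lying well inside the half
space. The right hand side does not depend on $a$. For the left hand side,
apply Lemma \ref{cluster} to $X=\Phi_{L_i}(v\Delta\psi)^2$. This variable
has bounded variance and range $\ell=O(L_i)$. Passing to the limit, we see
that the averaged left hand side is $O(R^{-1/12})$. Hence $v\cdot cv=0$ for
all $v$, and $c=0$.

{\it Step 3: a martingale.} Let $\mathcal H$ be the completion of the test
functions in the norm $\|\nabla f\|_2$. By (\ref{subg2}), $\xi$ extends to
$\mathcal H$. Let $\mathcal H_t$ be the closure of the test functions
supported in $\{x_1>t\}$, and let $\Pi_t$ be the orthogonal projection onto
it. Let $\mathcal F_t$ be generated by the $\Phi(g)$ with $g$ supported in
$\{x_1<t\}$. By (\ref{subg2}), observables are dense in $L^2(\mathcal F_t)$.
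Thus (\ref{null}) and Step 2 give
\begin{equation}
\E[\xi(f)\,|\,\mathcal F_t]=0\ ,\qquad
\E[\xi(f)^2\,|\,\mathcal F_t]=\E\,\xi(f)^2\ ,\qquad f\in\mathcal H_t\ .
\label{mart}
\end{equation}

If $f\perp\mathcal H_t$, then $\xi(f)$ is $\mathcal F_t$-measurable. Indeed,
an element of $\mathcal H$ which vanishes on $\{x_1<t\}$ lies in
$\mathcal H_t$, as one sees by translating, cutting off and mollifying it.
By duality, $-\Delta f$ is then a limit in $\|\cdot\|_{-1}$ of test
functions supported in $\{x_1<t\}$.

Fix a test function $f$. The map $t\mapsto\Pi_tf$ is continuous, equals $f$
for $t\le t_0$ with a suitable $t_0$, and tends to $0$ as $t\to\infty$. For
a partition $t_0<\dots<t_m=T$ put $f_j=\Pi_{t_j}f-\Pi_{t_{j+1}}f$. These
functions are mutually orthogonal, and
$f_j\in\mathcal H_{t_j}\cap\mathcal H_{t_{j+1}}^\perp$. By (\ref{mart}), the
$\xi(f_j)$ are martingale differences with deterministic conditional
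variances. Their sum is $\xi(f-\Pi_Tf)$. Moreover
\[
\sum_j\E|\xi(f_j)|^3\le C\,\|\nabla f\|_2^2\ \max_j\|\nabla f_j\|_2\ ,
\]
which tends to $0$ with the mesh. The martingale central limit theorem shows
that $\xi(f-\Pi_Tf)$ is Gaussian. Letting $T\to\infty$, so is $\xi(f)$. The
functions $-\Delta f$ are dense for $\|\cdot\|_{-1}$, so $\Phi$ is Gaussian.
\qed

\subsection{Fixed and cutoff dependent bare actions}
\label{ssec:results}

We can now draw the conclusions. Let $c_d=\Ga(\frac d2-1)/4\pi^{d/2}$. By
Theorem \ref{rp}, regularity is automatic in the two theorems below when
$\nu$ has a density.

\begin{thm}
\label{fixed}
Let $d\ge3$ and $N\ge1$, and let $\nu$ be arbitrary. For every ergodic
regular state there is a matrix $0\le Z\le1$ with the following properties.
As $L\to\infty$, the field $\Phi_L$ converges in law and with all moments to
the free field of covariance $Z/p^2$. Moreover
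\begin{equation}
G(x)=\big(Z+o(1)\big)\,c_d\,|x|^{2-d}\ ,\qquad|x|\to\infty\ .
\label{asym}
\end{equation}
\end{thm}

\pf The monotone functions $z_n$ have limits at $k=0$. So every sequence
$L_i\to\infty$ is stable, with the same $Z$, and Proposition \ref{gauss}
applies.

The remainder $\hat R=\hat G-Z/\epsilon$ obeys (\ref{der}), and
$|p|^2\hat R(p)\to0$ as $p\to0$ by Proposition \ref{two}. By interpolation,
also $|p|^{2+|\alpha|}\partial^\alpha\hat R(p)\to0$. Decompose $\hat R$
smoothly into dyadic shells around the points of $\pi\Z^d$, and integrate by
parts. The shell $|p|\approx2^{-j}$ contributes to $R(x)$ at most
\[
\vep_j\,2^{-j(d-2)}\min\{1,(2^j/|x|)^{d}\}\ ,\qquad\vep_j\to0\ .
\]
The sum over $j$ is $o(|x|^{2-d})$. Around the other points of the torus, a
shell contributes at most $C2^{-jd}\min\{1,(2^j/|x|)^{d+1}\}$, with sum
$O(|x|^{-d})$. The asymptotics of the lattice Green function then gives
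(\ref{asym}).
\qed

Set $Z_L=z_{e_1}(1/L)$. This matrix is nonincreasing in $L$.

\begin{thm}
\label{uniform}
For every test function $f$ and every $\vep>0$ there is a number
$K=K(d,N,f,\vep)$ with the following property. For every $\nu$, every
ergodic regular state and every $L_0\ge1$, the inequality
\begin{equation}
\Big|\,\big\langle e^{i\Phi_L(f)}\big\rangle
-e^{-\frac12(f,\,Z_L(-\Delta)^{-1}f)}\,\Big|\le\vep
\label{close}
\end{equation}
holds for all but at most $K$ of the scales $L=2^jL_0$, $j\ge0$.

Consequently, let $\Phi$ be any limit in law of fields $\Phi_{L_i}$ in such
states, with $L_i\to\infty$ and arbitrary measures $\nu_i$. Then its
canonical rescalings by $2^j$ converge to massless free fields as
$j\to-\infty$ and as $j\to+\infty$. If $\Phi$ is invariant under canonical
rescaling, it is a massless free field.
\end{thm}

\pf The function $\zeta={\rm tr}\,(z_{e_1}+z_{e_1+e_2})$ is nondecreasing,
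with values in $[0,2N]$. There is an integer $m=m(d,N,f,\vep)$ such that
(\ref{close}) holds whenever
\begin{equation}
L\ge2^m\qquad\mbox{and}\qquad\zeta(2^m/L)-\zeta(2^{-m}/L)\le1/m\ .
\label{good}
\end{equation}
Otherwise we could choose a counterexample for each $m$. The increments of
$z_n$ are positive matrices, so they are controlled by their traces. A
subsequence of the counterexamples would therefore be stable, contradicting
Proposition \ref{gauss}.

At most $m$ of the scales violate the first condition in (\ref{good}). Over
the remaining scales, the increments in the second condition add up to at
most $4Nm$. So we can take $K=m+4Nm^2$.

For the last statements, pass to a subsequence along which
$Z_{2^jL_i}\to Z^{(j)}$ for all $j\in\Z$. The rescaled field $\Phi^{(j)}$ is
the limit of $\Phi_{2^jL_i}$. It satisfies (\ref{close}), with $Z^{(j)}$,
for all but $K$ integers $j$. The matrices $Z^{(j)}$ are monotone and
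bounded, so they converge as $j\to\pm\infty$.
\qed

Two {\bf remarks} may help to place these results.

\begin{itemize}
\item {\it Irrelevant terms.}
Keeping all dimensionless bare couplings fixed, irrelevant ones included,
amounts to keeping $\nu$ fixed. By Theorem \ref{fixed} this never produces
an interacting canonical limit. By Theorem \ref{uniform}, no dependence on
the cutoff produces a non-Gaussian fixed point or limit cycle with canonical
scaling. So the scale invariant non-Gaussian solutions of the mean field
equations in \cite{Kop} have no counterpart among the continuum limits
considered here. A coupling which tends to zero in the ultraviolet remains
compatible with Theorem \ref{uniform}.

\item {\it Wave function renormalisation.}
Theorem \ref{fixed} applies in particular at a critical point. There it
shows that either $|x|^{d-2}G(x)\to0$, or the scaling limit is a nonzero
massless free field. This complements the four-dimensional result of
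\cite{Fro}, which concerns infinite wave function renormalisation. For the
critical $O(4)$ theory in four dimensions, at any coupling, triviality of
the scaling limit would follow from a lower bound
${\rm tr}\,G(x)\ge c|x|^{-2}$. We do not prove such a bound.
\end{itemize}

\section{The ordered phase of $O(N)$ theories}
\label{sec:on}

Let $N\ge2$, and let $\nu$ be invariant under $O(N)$. In the ordered phase
the missing lower bound on $Z$ is supplied by a Ward identity. The following
inequality is due to Mermin \cite{Mer}. We include the proof for our states.

\begin{lemma}
\label{mermin}
In an ergodic regular state with $M\ne0$, every unit vector $v\perp M$
satisfies
\[
v\cdot\hat G(p)\,v\ \ge\ \frac{|M|^2}{\langle|\vp_0|^2\rangle\ \epsilon(p)}\ .
\]
\end{lemma}

\pf Let $\Omega$ generate the rotations in the plane of $M$ and $v$, with
$\Omega M=|M|v$. For a finitely supported scalar $f$, let $\de$ be the
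derivative at $t=0$ along $\vp_x\mapsto e^{tf_x\Omega}\vp_x$. This flow
preserves $\nu$. So the Gibbs property gives
$\langle\de F\rangle=\langle F\,\de S\rangle$ for local polynomials $F$,
where $S$ is the kinetic term. All moments are finite, by the argument which
led to (\ref{subg}). Taking $F=\de S$ we find
\[
\langle(\de S)^2\rangle
=\sum_{x\sim y}(f_x-f_y)^2\,\langle\Omega\vp_x\cdot\Omega\vp_y\rangle
\le\langle|\vp_0|^2\rangle\,(f,-\Delta f)\ ,
\]
with the lattice Laplacian. For $F=\sum_x(-\Delta f)_x\,v\cdot\vp_x$ we have
$\langle\de F\rangle=|M|\,(f,-\Delta f)$. The Schwarz inequality gives
$\langle|\vp_0|^2\rangle\langle F^2\rangle\ge|M|^2(f,-\Delta f)$. Since $f$
is arbitrary, the claim follows by Fourier transformation.
\qed

Suppose now that $\nu$ has compact support, or that it has a density and
$\int e^{a|\vp|^2}d\nu<\infty$ for some $a>0$. This covers the spin models,
the $|\vp|^4$ theories at any coupling, and all nonpolynomial potentials
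which grow at least quadratically. Let $P(h)$ be the pressure in an external
field $he_1$, obtained from periodic boundary conditions (a subsequential
limit will do). The spontaneous magnetisation is $M^*=P'(0+)$.

\begin{lemma}
\label{exist}
There is an ergodic regular state with $|M|\ge M^*$.
\end{lemma}

\pf If $\nu$ has a density, take a limit of periodic measures in the field
$h>0$. It is regular by Theorem \ref{rp}. By convexity its magnetisation is
at least $(P(h)-P(0))/h\ge M^*$.

If $\nu$ has compact support, first convolve it with the uniform measure on
a ball of radius $\vep$. This changes the pressures by $O(\vep)$, uniformly
in the volume. We get a regular state with magnetisation at least
$M^*-O(\vep/h)$, and we let $\vep\to0$.

In both cases let $h\to0$. The second moments stay bounded, so Lemma
\ref{closed} i) gives a regular state for $\nu$ with
$\langle\vp^1_0\rangle\ge M^*$. By Lemma \ref{closed} ii), one of its
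ergodic components has the required properties.
\qed

Combining these two lemmas with Theorem \ref{fixed}, we arrive at

\begin{thm}
\label{goldstone}
Let $d\ge3$ and $N\ge2$. Let $\nu$ be $O(N)$ invariant as above, with
$M^*>0$. Then ergodic regular states with $M\neq0$ exist. In each of them,
the $N-1$ components of $\Phi_L$ orthogonal to $M$ converge, in law and with
all moments, to a nondegenerate massless free field. For unit vectors
$v\perp M$,
\[
\big\langle(v\cdot\vp_0)(v\cdot\vp_x)\big\rangle\sim
\frac{c_d\ v\cdot Zv}{|x|^{d-2}}\quad(|x|\to\infty)\ ,\qquad
\frac{|M|^2}{\langle|\vp_0|^2\rangle}\le v\cdot Zv\le1\ .
\]
If $\nu$ has a density, this applies to every ergodic state with $M\neq0$.
\end{thm}

For the spin model write $\vp=\sqrt\beta\,s$ with unit vectors $s_x$. The
transverse correlation of the spins is then asymptotic to
$\beta^{-1}(v\cdot Zv)\,c_d|x|^{2-d}$, and
$|\langle s_0\rangle|^2\le v\cdot Zv\le1$. By (\ref{ir}) we have
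$|\langle s_0\rangle|^2\ge1-C/\beta$, which recovers the amplitude of spin
wave theory at low temperature. The theorem itself holds at every
temperature at which the model is ordered, however close to the transition.

Two problems separate these results from a complete proof of triviality in
four dimensions. The first is to show that $Z$ stays positive at the
critical point. The second concerns cutoff dependent potentials, where one
has to show that the bounded number of exceptional scales in Theorem
\ref{uniform} can accommodate a mass but no interaction. Both must use that
the dimension is at least four, which our arguments never do.

\end{document}
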